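\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\hs}{\hspace{1cm}}
\newcommand{\B}{\Big}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\bpsi}{\bar\psi}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
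\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Triviality for QED in d=4}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Landau's zero charge conjecture, in the following form, for noncompact lattice QED in $d=4$ with an even number of Wilson fermions. Let the lattice spacing go to zero while the bare charge, the bare mass, and the normalization of the electron field vary in any way at all. Suppose that the field strength has a Euclidean invariant limit with a unique vacuum. Suppose also that the Coulomb dressed electron field has a non-zero propagator and at worst power law singularities. Then the renormalized charge is zero. The proof assumes neither weak coupling nor any scaling behavior at short distances.
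\end{abstract}

\section{Introduction}

\subsection{overview}

The ultraviolet problem for quantum electrodynamics (QED) asks whether the lattice spacing can be sent to zero, with suitable bare parameters, so that an interacting theory remains. In $d=3$ the model is super-renormalizable. There Dimock solved the renormalization problem for bounded fields \cite{Dim15} and later proved a stability bound \cite{Dim20}.

In the physical dimension $d=4$ the expected answer is negative. Landau and Pomeranchuk \cite{LaPo55} argued that the vacuum screens a point charge completely, whatever the bare charge. Their argument extrapolates perturbation theory, and it leaves room for an ultraviolet fixed point as contemplated by Gell-Mann and Low \cite{GeLo54}. A fixed point at strong coupling was indeed proposed \cite{Mir85}, \cite{KDK88}, although later simulations favor Landau's conclusion \cite{Goc98}.

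In this paper we prove that \emph{no choice of bare parameters gives a relativistic continuum limit with a non-zero charge and a polynomially bounded electron field}. The terms are defined in section \ref{limits}, and the result is theorem \ref{main}.

The argument starts from an old idea. If the charge stays finite at short distances, then the electromagnetic field becomes free there, and a free field has no sources \cite{ACGJ72}, \cite{BuFr77}; see \cite{Uni26} for a recent version. To turn this into a contradiction one has to know that the electron survives the short distance limit. This is usually put in by assuming a fixed point or a regular scaling behavior, see also \cite{DMV04}. We assume only a polynomial bound. The price is that the electron may be visible only in states far from the vacuum, and the free field equations have to be proved in all states of finite energy. We also have to show that the bare charge cannot go to infinity.

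Triviality for scalar fields is due to Aizenman \cite{Aiz82} and Fr\"ohlich \cite{Fro82} for $d>4$, and to Aizenman and Duminil-Copin \cite{AiDu21} for $d=4$. Those proofs rest on correlation inequalities which are not available for fermions. For QED in $d=4$ we mention K\"all\'en's formal argument that some renormalization constant is infinite \cite{Kal53}, Dimock's work on infrared asymptotic freedom for bounded fields \cite{Dim88}, and L\"uscher's upper bounds on the renormalized charge \cite{Lus90}. We know of no earlier proof that the charge vanishes in this model.

\subsection{the model}

The lattice is the torus $\bbT=(a(\bbZ+\frac12)/\ell\bbZ)^4$, where the spacing $a$ and the side $\ell$ are powers of 2. Points are written $z=(z_0,\bz)$. The planes $z_\mu\in a\bbZ$ lie midway between sites.

The gauge field $A$ is a real function on oriented bonds, odd under reversal, and $F=dA$ is the field strength. The fermi fields $\bpsi_\al(z),\psi_\al(z)$ are Grassmann variables with anti-periodic boundary conditions. The index $\al$ covers four spinor components and $N_f$ flavors, and $N_f$ is even. The action is
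\be
\frac{1}{2e_0^2}\|dA\|^2+\lan\bpsi,(\fD_A+m_0)\psi\ran
\ee
where sums are weighted by $a^4$ and $\fD_A$ is the Wilson--Dirac operator
\be
(\fD_A\psi)(z)=a^{-1}\sum_{\mu=0}^3\B(\psi(z)-\sum_\pm\frac{1\mp\ga_\mu}{2}\,e^{iaA(z,z\pm a\hat\mu)}\psi(z\pm a\hat\mu)\B)
\ee
We use the chiral representation of the $\ga_\mu$, which has one non-zero entry in each row. The bare charge $e_0>0$ and the bare mass $m_0\in\bbR$ are arbitrary. This is the model of \cite{Dim15} in one more dimension, with the charge absorbed in $A$.

The integral over $A$ is the Lebesgue integral over $(\ker d)^\perp$ combined with the invariant mean over $\ker d$. For gauge invariant quantities this is the same as fixing a gauge. The determinant for one flavor is real since $\ga_5\fD_A\ga_5=\fD_A^*$, and it is not zero at $A=0$. Since $N_f$ is even, the partition function $Z$ is positive and $F$ has a probability distribution. Normalized expectations are written $\lan\,\cdot\,\ran$. For a continuum two-form $f$ we define $F(f)$ by averaging $f$ over lattice cells and pairing it with $dA$.

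For a reflection $\theta$ in a plane $z_\mu\in a\bbZ$ let $\Theta$ be the antilinear, order reversing map with
\be
\Theta A(b)=A(\theta b)\hs\Theta\psi(z)=\bpsi(\theta z)\ga_\mu\hs\Theta\bpsi(z)=\ga_\mu\psi(\theta z)
\ee
The model is reflection positive \cite{OsSe78}. That is, $\lan\Theta X\cdot X\ran\geq0$ for gauge invariant $X$ supported in one half of the torus.

\subsection{the electron field}

A \emph{current} $h$ is a real function on oriented bonds, odd under reversal, which we think of as a flux. Let $A(h)=\sum_b aA(b)h(b)$, and let $\dv h(z)$ be the total flux leaving $z$. Following Dirac \cite{Dir55} we make the electron gauge invariant by attaching its Coulomb field. Let $c_x$ be the Coulomb flux of a unit charge at $x$ on the infinite three dimensional lattice at the time of $x$. Thus $c_x$ is a gradient, it vanishes at infinity, and $\dv c_x=\de_x$. Fix the sites
\be
x=\tfrac12(a,a,a,a)\hs y=x+(0,4,0,0)
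\ee

\begin{defn}
A \emph{dressing} is a current $h$ (one for each $a$) on the spatial bonds at time $a/2$, supported in a fixed bounded set, with $\dv h=\de_x-\de_y$. We require $h=c_x$ within distance $1$ of $x$ and $h=-c_y$ within distance $1$ of $y$. Away from these points $a^{-2}h$ is to converge to a smooth field, together with its difference quotients.
\end{defn}

Dressings are obtained by adding a curl to $c_x-c_y$. The electron propagator is the expectation of the gauge invariant quantity
\be
M=M_h=\bpsi_\al(x)\,e^{iA(h)}\,\psi_\beta(y)
\ee

We also need to measure the size of the electron field at a short distance $\de\leq\frac12$, a power of 2. Partition $\bbT$ into cubes of side $2\de$ centered on the points of $2\de\bbZ^4$. In the cube at the origin place $\bpsi_\al(x)$, together with the flux $c_x$ on the bonds which touch the cube. Alternatively place $\psi_\al(x)$ and $-c_x$. Extend this to the whole torus by repeated reflection in the faces of the cubes. The fluxes match across the faces. The result is a gauge invariant product of dressed fields with alternating charges, one in each cube, which we call a \emph{crystal}. Define
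\be
\zeta(\de)=\max_{\textrm{crystals}}\ |\lan\textrm{crystal}\ran|^{1/n_\de}\hs n_\de=(\ell/2\de)^4
\ee
A field of dimension $\De$ would have $\zeta(\de)$ of order $\de^{-\De}$.

\subsection{continuum limits}\label{limits}

\begin{defn}\label{cl}
A \emph{continuum limit with electrons} is a sequence of parameters $(a,\ell,e_0,m_0)$ with $a\to0$ and $\ell\to\infty$, such that the following hold.
\begin{itemize}
\item[(A)] The law of $F$ converges to a measure $\mu$ which is Euclidean invariant and ergodic under translations.
\item[(B)] There are a dressing, indices $\al,\beta$, a sequence of wave function renormalizations $Z_2>0$, and constants $C,p\geq0$, such that for each $\de$
\be\label{hypB}
\liminf\ Z_2^{-1}|\lan M\ran|>0\hs\limsup\ Z_2^{-1}\zeta(\de)^2\leq C\de^{-p}
\ee
\end{itemize}
\end{defn}

Condition (A) consists of the two Osterwalder--Schrader axioms which the lattice does not supply. The first part of (B) says that the renormalized electron field is not zero. The second part is a polynomial growth condition on its correlation functions, needed only for periodic arrays of points. The exponent $p$ is arbitrary, and no lower bound is assumed at short distances.

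Since $dF=0$, the covariance of $\mu$ at momentum $K$ is a scalar $\ka(K^2)$ times the projection onto exact forms. The function $\ka$ is the square of the running charge, and the \emph{renormalized charge} is defined by $e_R^2=\ka(0+)$. We will show that $\ka$ vanishes identically.

In section 2 we prove a chessboard estimate and deduce that the bare charge stays bounded. In section 3 we construct the operators of the continuum theory. In section 4 we show that at short distances the electromagnetic field is free in all states of finite energy. In section 5 we show that an electron would violate Gauss's law for this free field.

\bigskip
\noindent\textbf{Conventions}:
\begin{itemize}
\item The constant $C$ may change from line to line. Distances are in the sup metric.
\item Limits of bounded sequences are taken along a fixed free ultrafilter, so that they always exist.
\end{itemize}

\section{Lattice estimates}

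\subsection{a chessboard estimate}

We combine Gaussian domination \cite{FSS76} and the chessboard estimate \cite{FILS78} in one statement. Expand the fermion factor in the bond variables:
\be
\exp\B(-\lan\bpsi,(\fD_A+m_0)\psi\ran\B)=\sum_j w_j\,e^{iA(j)}
\ee
Here $j$ runs over integer currents with $|j(b)|\leq4N_f$, and $w_j$ is an element of the Grassmann algebra.

A \emph{configuration} $\om=(\si,h,f,S)$ consists of a product $\si$ of $|\si|$ fermi variables, a current $h$, a real lattice two-form $f$, and a set of bonds $S$. Define
\be
Z(\om)=\int\si\,e^{iA(h)}\sum_{j:\ j\neq0\textrm{ on }S}w_j\,e^{iA(j)}\,\exp\B(-\frac{1}{2e_0^2}\|dA-e_0^2f\|^2\B)
\ee
where the sum requires $j(b)\neq0$ for every $b\in S$.

We say $\om$ is \emph{admissible} at scale $\de$ if each cube of side $2\de$ in our partition is either empty or occupied, in the following sense. An \emph{empty} cube contains no fermi variable. In an \emph{occupied} cube, the fermi variable and the flux on the bonds touching the cube are those of some cube of a crystal. Furthermore $f=0$ on the plaquettes inside it, and no bond of $S$ touches it.

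If $S\neq\emptyset$ we require in addition that $|h|\leq\frac12$ on the bonds touching empty cubes, and that $e_0\geq e_1$. Here $e_1$ is a numerical constant so large that a normal variable with variance at least $e_1^2/16$, taken mod $2\pi$, has density at least $\frac12$ with respect to Haar measure.

\begin{lem}\label{chess}
Let $q=(16N_f+2)^8\exp(-e_0^2/128)$. If $\om$ is admissible at scale $\de$ then
\be
|Z(\om)|\leq Z\,\zeta(\de)^{|\si|}\,q^{|S|}
\ee
\end{lem}

\pr\textbf{step I}: Cut the torus in half by two opposite planes midway between sites. Let $\om^\pm$ be obtained by keeping $\om$ in one half and putting its image under $\Theta$ in the other half. On the cut bonds we keep $h$ and $S$ unchanged, and on the cut plaquettes we put $f=0$. We claim that
\be\label{schwarz}
|Z(\om)|^2\leq Z(\om^+)Z(\om^-)
\ee
and that $Z(\om^\pm)\geq0$ when $Z(\om)\neq0$.

If $\si e^{iA(h)}$ is not invariant under real gauge transformations then $Z(\om)=0$. Otherwise $\om^\pm$ are invariant as well, and in all three integrals we may set $A=0$ on the cut bonds. Insert $\exp(-\ep\sum_bA(b)^2)$ on the remaining bonds. The original integrals are recovered as $\ep\to0$, after a normalization which depends only on $\ep$.

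The integrand is now a product of a function of one half, a function of the other half, and cut terms. A cut plaquette contains an uncut bond $b$ and its image. By Fourier transformation its factor is
\be
\int e^{-itf'}\,e^{itA(b)}\,\Theta\big(e^{itA(b)}\big)\,\rho(t)\,dt
\ee
where $\rho>0$ and $f'$ is a real multiple of the value of $f$. The fermion factor of a cut bond is a sum of terms $X\Theta X$ as in \cite{OsSe78}. Each term has a definite value of $j$ on that bond, so the constraint from $S$ only deletes some of them. Therefore $Z(\om)$ has the form $\int\chi\,I_+\overline{I_-}\,d\nu$ with $\nu\geq0$ and $|\chi|=1$, while $Z(\om^\pm)=\int|I_\pm|^2d\nu$. The Schwarz inequality gives (\ref{schwarz}).

\medskip\noindent\textbf{step II}: Put $r(\om)=|Z(\om)|/Z\zeta(\de)^{|\si|}q^{|S|}$. (If $\zeta(\de)=0$ replace it by any positive number.) Both $|\si|$ and $|S|$ are the averages of their values for $\om^\pm$, so $r(\om)^2\leq r(\om^+)r(\om^-)$.

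Consider all configurations reached from $\om$ by repeated reflections. We allow the faces of the cubes as planes, and we allow all planes once there are no fermi variables. This is a finite set of admissible configurations. Take one which maximizes $r$. We may assume the maximum is positive, and then both its reflections are again maximizers.

Suppose the maximizer has an occupied cube. Reflect in a face of this cube, then in the end of the resulting row of two cubes, then in the end of the row of four, and so on in each direction. Since $\ell/2\de$ is a power of 2 we arrive at a crystal, with $f=0$ and $S=\emptyset$. Hence the maximum is at most 1.

Otherwise do the same with a single site in place of a cube. We arrive at a maximizer with $\si=1$ and $f=0$, in which either $S=\emptyset$ or every site meets a bond of $S$. In the first case $|Z(\om)|\leq Z$ because the determinant is non-negative.

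\medskip\noindent\textbf{step III}: In the second case $|S|\geq V/2$, where $V$ is the number of sites. We use lattice units. The determinant is $W(A)=\sum_jW_je^{iA(j)}\geq0$, so $|W_j|\leq W_0$. Let $\cN=\int\exp(-\|dA\|^2/2e_0^2)$.

Since $d^*d\leq16$, the Gaussian average of $e^{iA(j+h)}$ is at most $\exp(-e_0^2\|j+h\|^2/32)$. On $S$ we have $|j+h|\geq\frac12$. Thus
\be
|Z(\om)|\leq\cN\,W_0\,(8N_f+1)^{4V}\exp(-e_0^2|S|/128)
\ee
For the same reason the Gaussian field can be written $A'+A''$, with $A',A''$ independent and the $A'(b)$ independent normal variables of variance $e_0^2/16$. Integrating over $A'$ first gives $Z\geq\cN\,W_0\,2^{-4V}$. Since $4V\leq8|S|$ we get $r\leq1$. This completes the proof.

\begin{cor}\label{gauss}
Let $(\si,h,0,\emptyset)$ be admissible, and let $f$ be a complex two-form vanishing within distance $2a$ of the occupied cubes. Then
\be\label{gd}
|\lan\si\,e^{iA(h)}e^{F(f)}\ran|\leq\zeta(\de)^{|\si|}\exp\B(\frac12e_0^2\|\re f\|^2\B)
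\ee
\end{cor}

\pr Absorb $\im f$ into $h$, and complete the square for $\re f$.

\subsection{strong coupling}

\begin{thm}\label{strong}
There is a constant $e_*$ depending only on $N_f$ such that, for $e_0\geq e_*$, any $m_0$, and $a,\ell^{-1}$ sufficiently small,
\be
|\lan M\ran|\leq\zeta(\tfrac12)^2\exp(-1/a)
\ee
Hence in a continuum limit with electrons we eventually have $e_0<e_*$.
\end{thm}

\pr Take $\de=\frac12$. The cubes of $x$ and $y$ are occupied, and $h=\cO(a^2)$ on the bonds touching empty cubes. Let $\cB$ be the set of bonds at distance at least $2a$ from the occupied cubes.

Only currents with $\dv j=\de_y-\de_x$ contribute to $\lan M\ran$, and the support of such a current connects $x$ to $y$. Call a connected subset of $\cB$ \emph{long} if it has at least $1/a$ bonds and comes within distance 1 of $x$. Then $\{b\in\cB:j(b)\neq0\}$ has at least one long component. By inclusion-exclusion
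\be
1=\sum_{n\geq1}(-1)^{n+1}\sum_{\{C_1,\dots,C_n\}}1\big(C_1,\dots,C_n\textrm{ are components}\big)
\ee
where the $C_i$ are disjoint long sets, no two of them adjacent. Each indicator requires $j\neq0$ on $S=\cup_iC_i$, and $j=0$ on the other bonds of $\cB$ adjacent to $S$.

The condition $j(b)=0$ is imposed by shifting $aA(b)$ by an angle in the fermion factor and averaging over the angle. Changing variables, we trade the shift for a phase and a real two-form $f$ on the plaquettes containing $b$. So each term is an average of phases times $Z(\om)/Z$ with $\om$ admissible. By lemma \ref{chess} it is at most $\zeta(\frac12)^2\prod_iq^{|C_i|}$.

The number of long sets with $s$ bonds is at most $Ca^{-4}c^s$ for a numerical constant $c$. Therefore
\be
|\lan M\ran|\leq\zeta(\tfrac12)^2\B[\exp\B(Ca^{-4}\sum_{s\geq1/a}(cq)^s\B)-1\B]
\ee
Choose $e_*\geq e_1$ so that $cq\leq\exp(-2)$ for $e_0\geq e_*$. This gives the bound. The last statement follows since (\ref{hypB}) keeps $\zeta(\frac12)^2/|\lan M\ran|$ bounded.

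\section{The continuum theory}

From now on we fix a continuum limit with electrons. We divide $M$, and the corresponding quantity for any other dressing, by $\lan M\ran$. By theorem \ref{strong} and (\ref{gd}), both on the lattice and for $\mu$,
\be\label{subg}
|\lan e^{F(f)}\ran|\leq\exp\B(\frac12e_*^2\|\re f\|^2\B)
\ee
So exponential moments converge, and $F(f)$ is defined for all $f\in L^2$. The measure $\mu$ is reflection positive and $dF=0$.

\subsection{slab operators}

Let $\cE$ be the span of the $e^{F(f)}$ with $f$ smooth, complex, and compactly supported in $z_0<0$. Let $\cH$ be the completion of $\cE$ in the semi-inner product $\lan\hat X,\hat Y\ran=\lan\Theta X\cdot Y\ran_\mu$. Let $\Om=\hat1$, let $H$ be the Hamiltonian, and let $P_\La$ be its spectral projection for $[0,\La]$. For an observable $O$ in the slab $s\leq z_0\leq t$ we define
\be
\lan\hat X,[O]_{s,t}\hat Y\ran=\lim\ \lan(\Theta X)_t\,O\,Y_s\ran
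\ee
where the subscripts on the right are time translations. Later times stand to the left, and adjacent slabs compose by multiplication.

In the limit the spatial positions of $x,y$ are $0$ and $(4,0,0)$. A function of $z$ with bounded support is \emph{$\de$-allowed} if it vanishes for $\bz$ in a neighborhood of the two closed cubes of side $2\de$ centered on these points.

\begin{lem}\label{slab}
Let $f\in L^2$ be supported in the slab, and in the second inequality let it be $\de$-allowed. Then the following are well defined operators on $\cH$, entire in $f$, and
\be\label{slabbound}
\begin{split}
\|[e^{F(f)}]_{s,t}\|&\leq\exp\big(\tfrac12e_*^2\|\re f\|^2\big)\\
\|[Me^{F(f)}]_{-\de,\de}\|&\leq C\de^{-p}\exp\big(\tfrac12e_*^2\|\re f\|^2\big)
\end{split}
\ee
\end{lem}

\pr We treat the second case, the first being simpler. By (\ref{gd}), (\ref{hypB}) and Cauchy estimates, the lattice expectations are equicontinuous in $f\in L^2$. So we may assume that $f$ is smooth and supported in the open slab. For the same reason the limit is the same for any lattice approximations of $f$ which converge in $L^2$ and stay away from the two cubes.

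Let $O=Me^{F(f)}$. On the lattice write $OY$ for the observable obtained by moving $Y$ back by $2\de$ and putting $O$ in the vacated slab. Write $O^*$ for the same operation with $\Theta O$. With the lattice seminorm $\|Y\|^2=\lan\Theta Y\cdot Y\ran$, translation invariance and repeated use of the Schwarz inequality give
\be
\|OY\|^2\leq\|Y\|^{2-2^{-n}}\,\|(O^*O)^{2^n}Y\|^{2^{-n}}
\ee
for fixed $n$ and large $\ell$. The square of the last seminorm is the expectation of a stack of $2^{n+2}$ slabs, each with two occupied cubes. By (\ref{gd}) its limit is at most $C_Yb^{2^{n+2}}$, where $b$ is the right side of (\ref{slabbound}).

Take the lattice limit and then let $n\to\infty$. This gives $\lim\|OY\|\leq b\|\hat Y\|$. One more Schwarz inequality shows that $[O]_{-\de,\de}$ is well defined with norm at most $b$. Analyticity follows from Vitali's theorem. This completes the proof.

\bigskip

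For $f=0$ we can write $[M]_{-\de,\de}=e^{-\de H}Me^{-\de H}$. This defines a quadratic form $M$ with $\lan\Om,M\Om\ran=1$ and $\|P_\La MP_\La\|\leq C(1+\La)^p$. It extends continuously to $C^\infty(H)=\cap_nD(H^n)$.

\subsection{fields}\label{fields}

By (A) and (\ref{subg}) the moments of $\mu$ satisfy the Osterwalder--Schrader axioms, including the growth condition. So they come from a Wightman field $\cF$ on $\cH$ \cite{OsSc75}. In particular the translations $U(z)$ satisfy the spectrum condition, the field is local, and the vacuum is unique and clusters.

We write $\cF(\xi)$ for the field smeared in Minkowski space. We write $\cF(v)$, with electric and magnetic parts $E(v),B(v)$, for the field at time zero smeared with a function $v$ on $\bbR^3$. Apart from a factor $i$ in the electric components,
\be
[F(f)]_{s,t}=\int_s^te^{-(t-u)H}\cF(f(u))e^{-(u-s)H}du
\ee

Take $f=v$ on a time interval of length $1/\La$. By lemma \ref{slab} and a Cauchy estimate the left side has norm at most $C\La^{-1/2}\|v\|_2$. In the spectral representation of $H$ the right side is $\La^{-1}\cF(v)$ multiplied by $m(E/\La,E'/\La)$, where $m(E,E')=\int_0^1e^{-(1-u)E-uE'}du$. On $[0,1]^2$ the function $1/m$ agrees with the Fourier transform of an integrable function. So the multiplication can be undone by a bounded operation, and
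\be\label{formbound}
\|P_\La\cF(v)P_\La\|\leq C\La^{1/2}\|v\|_2
\ee

The same kind of bound holds for $\cF(\xi)$ and for its repeated commutators with $H$, since $[H,\cF(\xi)]=\cF(i\pa_0\xi)$. In a dyadic decomposition of $H$ the off-diagonal blocks of $\cF(\xi)$ therefore decay rapidly, and for all real $s$
\be\label{Hbound}
\|(1+H)^s\cF(\xi)(1+H)^{-s-1/2}\|\leq C(s,\xi)
\ee

We use the following standard consequences of such bounds (\cite{DrFr77}, and chapter 19 of \cite{GlJa87}). For real $\xi$ the operator $\cF(\xi)$ is essentially self-adjoint on any core for $H$. The unitaries $e^{i\cF(\xi)}$ preserve $D(H)$, and they commute for spacelike separated supports. Let $\fA(\cO)$ be the von Neumann algebra generated by those with support in the region $\cO$.

\subsection{sources}

Let $g\in C_c^\infty(\bbR^3,\bbC^3)$. Since $dF=0$, the Euclidean magnetic field at a sharp time is a random variable $B(g,t)=F(f)$. Indeed let $\chi$ fall from $1$ to $0$ on $[t,t+\tau]$, and take $f$ on this interval with magnetic part $-\chi'g$ and electric part $\chi\curl g$, with the appropriate sign. Then
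\be\label{sharp}
\|f\|^2\leq C(\tau^{-1}\|g\|_2^2+\tau\|\curl g\|_2^2)
\ee
We can equally use an interval before $t$. Similarly $B(g,t)-B(g,s)=F(f)$ with $f$ purely electric and equal to $\pm\curl g$ on $(s,t)$. The same identities hold on the lattice.

For real $g$ the variable $B(g,0)$ is invariant under $\Theta$. So multiplication by $e^{iB(g,0)}$ defines a unitary operator $W(g)=e^{iB(g)}$ on $\cH$. These operators commute and depend only on $\curl g$.

A \emph{source} is a step function $G(t)$ with values in $C_c^\infty(\bbR^3,\bbC^3)$. If $G=g_i$ on $(t_{i-1},t_i)$, define the electric two-form $f_G$ by
\be
F(f_G)=\sum_i\B(B(g_i,t_i)-B(g_i,t_{i-1})\B)
\ee
With $G$ restricted to $(s,t)$ we define
\be
T_{s,t}(G)=[e^{iF(f_G)}]_{s,t}\hs N_{s,t}(G)=[Me^{iF(f_G)}]_{s,t}
\ee
In the second case $s<0<t$, and $G$ is $\de$-allowed for some $\de$. For a real constant source
\be\label{twist}
T_{s,t}(g)=W(g)e^{-(t-s)H}W(g)^*
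\ee
We measure sources by
\be\label{star}
\|G\|_*=\B(\int\|\curl G(t)\|_2^8\,dt\B)^{1/8}\hs\textrm{so that}\hs\|f_G\|\leq(t-s)^{3/8}\|G\|_*
\ee

\begin{lem}\label{smooth}
Let $g$ be real, $\|G\|_*\leq R$ and $0<t-s\leq2$. With constants depending only on $e_*$ and the displayed parameters:
\begin{enumerate}
\item $\|B(g)(1+H)^{-3/5}\|\leq C(g)$ and $\|B(g)^2P_\La\|\leq C(g,\La)$.
\item $\|(1+H)^rW(g)(1+H)^{-r}\|\leq C(g,r)$ for $0\leq r<\frac12$.
\item $\|(1+H)^{1/3}T_{s,t}(G)\|\leq C(R)(t-s)^{-1}$, and likewise for $T_{s,t}(G)^*$.
\end{enumerate}
\end{lem}

\pr By (\ref{sharp}) and Cauchy estimates, $\|[B(g,0)^{2n}]_{-\tau,\tau}\|\leq C\tau^{-n}$ for $\tau\leq1$. Hence $\|B(g)^nP_\La\|\leq C\La^{n/2}$ for $\La\geq1$, which gives part 1.

By (\ref{twist}) and a Cauchy estimate, $\|[W(g),e^{-\tau H}]\|\leq C\tau^{1/2}$ for $\tau\leq1$. Part 2 follows because, for $0<r<1$, the norm $\|(1+H)^r\Psi\|^2$ is equivalent to
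\be
\|\Psi\|^2+\int_0^1\tau^{-2r-1}\|(1-e^{-\tau H})\Psi\|^2d\tau
\ee

In the same way $\|T_{t-\eta,t}(G)-e^{-\eta H}\|\leq C\eta^{3/8}$. Write $T_{s,t}=T_{t-\eta,t}T_{s,t-\eta}$ and take $\eta=\La^{-9/10}$. If $\eta\leq t-s$ this gives $\|(1-P_\La)T_{s,t}\|\leq C\La^{-27/80}$. Since $27/80>1/3$, part 3 follows by summing over dyadic $\La$. The adjoint is an operator of the same form. This completes the proof.

\bigskip

By part 1 and interpolation, $B(g)$ is a bounded form on $D(H^{3/10})$. By (\ref{Hbound}) and part 2 so are $\cF(\xi)$ and $W(g)\cF(\xi)W(g)^*$.

\subsection{locality}

By a \emph{half-space} we mean a set $\Pi=\{\pm z_j>c\}$ in $\bbR^3$ with $j=1,2,3$ and $c$ a dyadic rational. For an open set $D\subset\bbR^3$ we say that $\cF(\xi)$ is \emph{localized in $D$} if $\xi$ has compact support in $\{|z_0|<\textrm{dist}(\bz,D^c)\}$.

\begin{lem}\label{local}
Let $\Pi$ be a half-space and let $Y=\cF(\xi)$ be localized in $\Pi$.
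\begin{enumerate}
\item If $g$ is real and vanishes near the closure of $\Pi$, then $W(g)$ commutes with $Y$.
\item Suppose the closure of $\Pi$ contains neither $0$ nor $(4,0,0)$. Then there is a real $g\in C_c^\infty$, independent of $Y$ and vanishing near these points, with $\curl g=h$ in $\Pi$. There is also a form $M'$ on $C^\infty(H)$ which commutes with $Y$, such that for small $\eta$
\be\label{redress}
N_{-\eta,\eta}\big(g1_{(0,\eta)}\big)=W(g)\,e^{-\eta H}M'e^{-\eta H}
\ee
\end{enumerate}
Here $h$ denotes the continuum limit of the dressing.
\end{lem}

\pr We first construct $g$ for part 2. In a slightly larger half-space the lattice dressing has bounded support and no divergence. So it is the curl of the field obtained by summing it along the direction $j$ from infinity. Multiply this field by a smooth function of $z_j$ which equals 1 near the closure of $\Pi$ and vanishes before the boundary of the larger half-space. The resulting lattice fields converge smoothly to a field $g$.

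The current $h'=h-\curl g$ vanishes near the closure of $\Pi$ and agrees with $h$ near $x$ and $y$. So lemma \ref{slab} applies to $M_{h'}=Me^{-iB(g,0)}$ for small $\de$, and it defines a form $M'$. The identity (\ref{redress}) follows from $Me^{iB(g,\eta)-iB(g,0)}=e^{iB(g,\eta)}M_{h'}$.

Now let $O$ be either $e^{iB(g,0)}$ as in part 1, or $M_{h'}$. We use the same letter for the corresponding form. Let $X_1,X_2\in\cE$ have their sources outside the closure of $\Pi$. Such vectors are dense in $\cH$. Indeed any element of $\cE$ can be translated out of $\Pi$, and its vector is analytic in the translation by the spectrum condition.

Let $v$ be supported in $\Pi$ at distance more than $d$ from the boundary. Consider the Euclidean expectation
\be
u(s)=\lim\ \lan(\Theta X_1)_1\,F(v,s)\,O\,(X_2)_{-1}\ran
\ee
where $F(v,s)$ is the field at time $s$; at first this is a distribution in $s$. We use reflection positivity in the boundary of $\Pi$, with $z_j$ playing the role of time. The product of $O$ with the two $X$'s has a bounded seminorm by (\ref{gd}). So it defines a vector $\Xi$ in the corresponding Hilbert space, which is a copy of $\cH$.

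Then $u(s)$ is the inner product of $\Xi$ with a vector $e^{isP'}e^{-dH'}\Phi$, where $H',P'$ are the energy and a component of momentum for this copy. The vector $\Phi$ exists because the two point function is smooth at separated points. By the spectrum condition $u$ is analytic in $|\im s|<d$.

On the other hand, with $\Phi_i=e^{-H}\hat X_i$ and up to a constant factor,
\be
u(s)=\begin{cases}\lan\Phi_1,e^{sH}\cF(v)e^{-sH}O\,\Phi_2\ran&0<\re s<1\\
\lan\Phi_1,O\,e^{sH}\cF(v)e^{-sH}\Phi_2\ran&-1<\re s<0\end{cases}
\ee
The two boundary values on the imaginary axis agree for $|\im s|<d$. So $O$ commutes with $\cF(v)$ smeared over real times in $(-d,d)$, as a form between the $\Phi_i$. These vectors are dense in $C^\infty(H)$. A general $\xi$ is a limit of sums of such product test functions. This completes the proof.

\begin{cor}\label{wcomm}
If $Y$ is localized in an open cube $D$, and $g$ is real with $\curl g=0$ in $D$, then $W(g)YW(g)^*=Y$.
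\end{cor}

\pr Subtracting a gradient we may assume that $g=0$ on a slightly smaller cube. Then $g$ is a sum of six fields, each supported beyond one face of a cube in which $Y$ is still localized. Apply part 1 of the lemma to each of them.

\section{Short distances}

\subsection{the scaling limit}

By (\ref{subg}) the running charge satisfies $0\leq\ka\leq e_*^2$. The K\"all\'en--Lehmann representation then reads
\be\label{KL}
\ka(K^2)=\int_0^\infty\frac{K^2}{K^2+s}\,d\rho(s)\hs e_\infty^2\equiv\int_0^\infty d\rho(s)\leq e_*^2
\ee
with $\rho\geq0$. Subtractions are excluded since $\ka$ is bounded. Thus $F=0$ if and only if $e_\infty=0$.

Let $\de_k\to0$ be any sequence. By \emph{theory $k$} we mean the theory of the field $\de_k^2F(\de_kz)$, with Hamiltonian $H_k=\de_kH$ and local algebras $\fA_k(\cO)=\fA(\de_k\cO)$. In four dimensions the bound (\ref{subg}) is scale invariant. So (\ref{formbound}), (\ref{Hbound}) and lemma \ref{smooth} hold in theory $k$ with constants independent of $k$. By (\ref{KL}) the two point function converges to that of the free Maxwell field with charge $e_\infty$.

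We take the limit in a way that keeps all states of finite energy; compare the scaling algebras of \cite{BuVe95}. Let $\cH_\infty$ be the space of bounded sequences $\Psi=(\Psi_k)$ in $\cH$ with
\be
\lim_{\La\to\infty}\lim_k\|1(H_k>\La)\Psi_k\|=0
\ee
The inner product is $\lim_k\lan\Phi_k,\Psi_k\ran$, and we divide by null sequences. This is a Hilbert space. It carries a continuous representation $U(z)$ of the translations which satisfies the spectrum condition. We again write $H$ and $\Om$ for the Hamiltonian and the constant sequence $\Om$.

By (\ref{Hbound}) the fields act on the dense domain $\cD$ of sequences for which each $\|H_k^n\Psi_k\|$ is bounded. They define a local covariant field $\cF$ on $\cH_\infty$, which satisfies (\ref{formbound}) and (\ref{Hbound}). There is no reason for $\Om$ to be cyclic. So an operator which annihilates $\Om$ is not obviously zero, and we deal with this next.

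\subsection{local operators at finite energy}

For a bounded operator $X$ let $X(z)=U(z)XU(z)^*$. For $\beta\in C_c^\infty(\bbR^4)$ let $X_\beta=\int\beta(z)X(z)dz$. We fix $\beta\geq0$ with $\int\beta=1$ and $\beta(0)>0$.

The next lemma says that a state of finite energy looks like the vacuum almost everywhere. Related statements appear in \cite{BuFr82}, \cite{Buc90}, and under a phase space condition in \cite{Dyb08}. We need constants which are independent of the scale.

\begin{lem}\label{sob}
Let $\cO$ be bounded. In theory $k$ let $X\in\fA_k(\cO)$ with $\|X\|\leq1$, and let $\Phi,\Psi$ be unit vectors with energy at most $\La$. Then
\be\label{L6}
\B\|\,\lan\Phi,\big(X_\beta(0,\bz)-\lan\Om,X\Om\ran\big)\Psi\ran\,\B\|_{L^6(\bbR^3,d\bz)}\leq C\La^{1/2}
\ee
where $C$ depends only on $\cO$ and $\beta$.
\end{lem}

\pr We may assume that $\Phi=\Psi$ and $X=X^*$. Let $u(\bz)=\lan\Psi,X_\beta(0,\bz)\Psi\ran$. Choose a cubic lattice of points $\bz_i$, so widely spaced that the operators $X_i=X_\beta(0,\bz_i)$ are localized in mutually spacelike regions. Let $H_\pm\geq0$ be the energy plus or minus a component of the momentum. Then $[H_\pm,X_i]$ is bounded by a constant and is localized with $X_i$.

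For finitely many real $\la_i$ put $V=\exp(i\sum_i\la_iX_i)$. By locality
\be
0\leq V^*H_\pm V=H_\pm+\sum_i\B(e^{-i\la_iX_i}H_\pm e^{i\la_iX_i}-H_\pm\B)
\ee
The $i$th term differs from $i\la_i[H_\pm,X_i]$ by at most $C\la_i^2$ in norm. Take the expectation in $\Psi$ and optimize in the $\la_i$. This gives
\be
\sum_i|\lan\Psi,[H_\pm,X_i]\Psi\ran|^2\leq C\La
\ee
Subtracting the two cases we get $\sum_i|\nabla u(\bz_i)|^2\leq C\La$. Averaging over translates of the lattice gives $\|\nabla u\|_2^2\leq C\La$.

By locality and clustering $u(\bz)\to\lan\Om,X\Om\ran$ as $\bz\to\infty$. The result is now the Sobolev inequality in $\bbR^3$.

\begin{lem}\label{null}
\hfill
\begin{enumerate}
\item Let $X_k\in\fA_k(\cO)$ be a bounded sequence with $\lim_k\|X_k\Om\|=0$. Then $\lim_k\|X_k\Psi_k\|=0$ for every $\Psi\in\cH_\infty$.
\item Let $X$ be a polynomial in the fields on $\cH_\infty$, smeared with compactly supported test functions. If the vector $X\Om$ is translation invariant, then $X=\lan\Om,X\Om\ran$ on $\cD$.
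\end{enumerate}
\end{lem}

\pr (1.) The operators $b_k=(X_k^*X_k)_\beta$ have bounded commutators with $H_k$. So they define an operator $b\geq0$ on $\cH_\infty$, and $b\Om=0$. The sequence $X_k$ defines a bounded map $X$ from $\cH_\infty$ into the Hilbert space of all bounded sequences modulo null sequences. We have
\be
\lan\Phi,b\Phi\ran=\int\beta(z)\|XU(z)^*\Phi\|^2dz
\ee
If $b\Phi=0$ then $XU(z)^*\Phi=0$ for $z$ near the origin. By the spectrum condition this function is the boundary value of an analytic function, so it vanishes for all $z$. Hence $\ker b$ is translation invariant and is contained in $\ker X$. Let $\mathsf P$ be the projection onto its orthogonal complement.

The operators $1-e^{-tb_k}$ have norm at most one, and they are localized in a region independent of $t$ and $k$. Their vacuum expectations tend to zero as $k\to\infty$. Apply lemma \ref{sob} to them and let $k\to\infty$. The functions in (\ref{L6}) are equicontinuous, so for a unit vector $\Psi\in\cH_\infty$ of bounded energy and any ball $\cB$
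\be
\big\|\,\lan\Psi,(1-e^{-tb})_\beta(0,\bz)\Psi\ran\,\big\|_{L^6(\cB)}\leq C_\Psi
\ee
with $C_\Psi$ independent of $t$ and $\cB$.

As $t\to\infty$ the operator $1-e^{-tb}$ converges strongly to $\mathsf P$, which commutes with translations. So the constant $\lan\Psi,\mathsf P\Psi\ran$ is in $L^6(\bbR^3)$, and it must be zero. Thus $\mathsf P=0$, and hence $X=0$.

\medskip\noindent(2.) Subtracting a constant we may assume $\lan\Om,X\Om\ran=0$. Let $X_k$ be the same polynomial in theory $k$, with test functions supported in $\cO$. The self-adjoint fields commute with the commutant $\fA_k(\cO)'$. So $X_k$ and its formal adjoint are defined on the span of $\fA_k(\cO)'C^\infty(H)$, and the closure $\bar X_k$ on this domain is affiliated with $\fA_k(\cO)$.

Put $X_k^t=\bar X_k1(|\bar X_k|\leq t)$. Then $\|(X_k-X^t_k)\Om\|\leq t^{-1}\|X_k^*X_k\Om\|\leq Ct^{-1}$. Apply lemma \ref{sob} to $X_k^t/t$ between the vectors $\Phi=X\Om$ and $\Om$, and let $k\to\infty$. Both vectors are translation invariant and they are orthogonal. So the function in (\ref{L6}) becomes the constant $t^{-1}\lim_k\lan\Phi_k,X_k^t\Om\ran$, which must therefore vanish. Letting $t\to\infty$ we get $X\Om=0$.

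Now for $\ep>0$ the projections $Q_k=1(|\bar X_k|>\ep)$ satisfy $\|Q_k\Om\|\leq\ep^{-1}\|X_k\Om\|\to0$. For $\Psi\in\cD$
\be
\|X_k\Psi_k\|^2\leq\ep^2\|\Psi_k\|^2+\|Q_k\Psi_k\|\,\|X_k^*X_k\Psi_k\|
\ee
By part 1 the last term tends to zero. Since $\ep$ is arbitrary $X\Psi=0$. This completes the proof.

\subsection{the free field}

\begin{lem}\label{free}
The following hold on all of $\cH_\infty$.
\begin{enumerate}
\item $\cF$ satisfies Maxwell's equations without sources, and its commutator is that of the free field with charge $e_\infty$. In particular
\be\label{maxwell}
\begin{gathered}
E(\nabla\la)=0\hs[H,B(g)]=iE(\curl g)\hs[H,[H,E(v)]]=-E(\De v)\\
i[B(g),E(v)]=e_\infty^2\int v\cdot\curl g
\end{gathered}
\ee
\item If $v\in C_c^\infty(D)$ with $D$ open, then $\cF(v)=\cF(\xi)$ for some $\cF(\xi)$ localized in $D$.
\item For real $g$ the operators $W_k(g)$ define a unitary $W(g)$, and for $Y=\cF(\xi)$ we have $W(g)YW(g)^*=Y+i[B(g),Y]$ as forms on $D(H^{1/3})$.
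\end{enumerate}
\end{lem}

\pr (1.) The two point function is free, so $\pa^\mu\cF_{\mu\nu}\Om=0$. By lemma \ref{null} we have $\pa^\mu\cF_{\mu\nu}=0$. Together with $d\cF=0$ this gives the wave equation for each component.

For the commutator we follow the proof of the Jost--Schroer theorem \cite{Poh69}. Let $c(z,w)$ be the commutator of two components at the points $z\pm w/2$. For $\Phi\in\cH_\infty$ with spectral measure $\mu_\Phi$ we can write
\be
\lan\Phi,c(z,w)\Om\ran=\int e^{iK\cdot z}u(K,w)\,d\mu_\Phi(K)
\ee
where $u(K,\cdot)$ is a tempered distribution for almost every $K$ in the closed forward cone. It vanishes for spacelike $w$. The two wave equations say that $K\cdot\pa_wu=0$ and $(\Box_w-K^2/4)u=0$, with the Minkowski metric.

Suppose $K\neq0$. Then $u$ is a distribution on $\bbR^4/\bbR K$. Every line parallel to $K$ contains spacelike points, except the one through the origin. So $u$ is supported at a single point of the quotient. It also satisfies a non-trivial equation with constant coefficients, and hence it is zero.

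Thus only $K=0$ contributes, and the smeared commutator applied to $\Om$ is translation invariant. By lemma \ref{null} the commutator is equal to its vacuum expectation.

\medskip\noindent(2.) Let $u$ solve the wave equation with initial data $u=0$, $\pa_0u=v$. Let $\chi(z_0)$ rise from 0 to 1 in a short interval around zero. By Green's formula we can take $\xi=\pm\Box(\chi u)$.

\medskip\noindent(3.) By part 2 of lemma \ref{smooth} the operators $W_k(sg)$ preserve $\cH_\infty$ and define a unitary group there. By part 1 of that lemma this group is differentiable on vectors of bounded energy, with derivative $iB(g)$. Now $B(g)=\cF(\xi')$ for some $\xi'$, and by (\ref{Hbound}) this is essentially self-adjoint on those vectors. So $W(g)=e^{i\cF(\xi')}$, and this operator preserves $D(H)$. The identity follows on $D(H)$ by differentiating in $s$, since the commutator is a number. It extends by continuity. This completes the proof.

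\section{The main theorem}

\subsection{the theorem}

\begin{thm}\label{main}
In any continuum limit with electrons the field strength $F$ vanishes almost surely. In particular $e_R=0$.
\end{thm}

\rems
\begin{enumerate}
\item No condition is imposed on $e_0$, $m_0$ or $Z_2$. The theorem applies to critical points at weak, intermediate, or infinite bare coupling.

\item The field $F$ is normalized so that the electron has unit charge. So $F=0$ means that electrons and photons do not interact. This is the outcome Landau predicted, and the hypotheses allow it: for free massive fermions (B) holds with $p=3$, by Hadamard's inequality.

\item Equivalently, suppose that (A) holds and $e_R>0$. Then for every normalization the electron propagator is not bounded away from zero, or else the electron field obeys no polynomial bound at short distances. This excludes an ultraviolet fixed point at which the electron field has any finite dimension.

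\item The dimension enters through the scale invariance of (\ref{subg}). In $d=3$ the dimensionless charge goes to zero at short distances, as in \cite{Dim15}. The jump computed below then vanishes and there is no contradiction.

\item We do not prove the expected logarithmic rate at which the charge goes to zero. We also say nothing about limits which are not Euclidean invariant, or about odd $N_f$ when the determinant changes sign.
\end{enumerate}

\subsection{proof of the theorem}

Suppose that $F\neq0$, so that $e_\infty>0$. We will find states in $\cH_\infty$ between which the electric field jumps by the Coulomb field of a point charge. This will contradict $\dv E=0$.

\subsubsection{choice of scale}

For $\de\leq\frac12$ a power of 2 define
\be
\nu(\de)=\sup\B\{\|N_{-\de,\de}(G)\|:\ G\textrm{ is }\de\textrm{-allowed and }\de^{3/8}\|G\|_*\leq1\B\}
\ee
By (\ref{star}) and lemma \ref{slab} we have $\nu(\de)\leq C\de^{-p}$. Taking $G=0$ gives $\nu(\de)\geq\lan\Om,M\Om\ran=1$. Hence $\de^{p+1}\nu(\de)$ is positive and tends to zero. Let $\de_k$ be a point at which it attains its maximum over $\de\leq2^{-k}$. Then
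\be\label{regular}
\nu(t\de_k)\leq t^{-p-1}\nu(\de_k)
\ee
for every $t\leq1$ which is a power of 2. A selection of regular scales is also used in \cite{AiDu21}.

We pass to theory $k$ for this sequence, and we divide $M$ by $\nu(\de_k)$. The quantity $\de^{3/8}\|G\|_*$ is scale invariant. Let $Q=(-1,1)^3$. There are unit vectors $\Psi_k,\Psi_k'$, and sources $G_k$ vanishing on $Q$ with $\|G_k\|_*\leq1$, such that
\be\label{nonzero}
|\lan\Psi_k,N_{-1,1}(G_k)\Psi_k'\ran|\geq\tfrac12
\ee
In these units the dressing in $Q$ is
\be
\bh(\bz)=\frac{\bz}{4\pi|\bz|^3}
\ee
with the Euclidean norm. The second fermion is far away on the ray $\cR=\{(s,0,0):s\geq0\}$.

We consider perturbed sources $G=G_k+G'$. Here $G'$ is supported in a fixed compact subset of $Q-\{0\}$, and $\|G'\|_*\leq R$. If $t$ is a small power of 2, depending only on the compact set and on $R$, then $G$ is one of the sources in the supremum defining $\nu(t\de_k)$. So (\ref{regular}) applies. Composing with the bounded operators $T$ we get
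\be\label{Nbound}
\|N_{-t,t}(G_k+G')\|\leq Ct^{-p-1}\hs0<t\leq1
\ee
with $C$ independent of $k$. This is the reason for including sources in the definition of $\nu$.

\subsubsection{insertions}

For $0<|t|\leq\frac12$ define vectors $\Psi^\pm_k(t)$ by
\be
\begin{array}{lll}
\Psi_k^+(t)=T_{t,1}(G)^*\Psi_k\qquad&\Psi_k^-(t)=N_{-1,t}(G)\Psi_k'\qquad&t>0\\[3pt]
\Psi_k^+(t)=N_{t,1}(G)^*\Psi_k&\Psi_k^-(t)=T_{-1,t}(G)\Psi_k'&t<0
\end{array}
\ee
They are continuous in $t\neq0$. By (\ref{Nbound}) and part 3 of lemma \ref{smooth}, splitting the slab at $\pm t/2$,
\be\label{vec}
\|(1+H_k)^{1/3}\Psi_k^\pm(t)\|\leq C|t|^{-p-2}
\ee
They are analytic in $G'$. So by a Cauchy estimate they are Lipschitz in $G'$ for the norm $\|\cdot\|_*$, with a bound of the same form.

For a form $X$ bounded on $D(H_k^{3/10})$ we define the insertion of $X$ at time $t$ by
\be
\phi^k_X(t)=\lan\Psi_k^+(t),X\Psi_k^-(t)\ran
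\ee
It is continuous for $t\neq0$. The value $\phi^k_1=\lan\Psi_k,N_{-1,1}(G)\Psi_k'\ran$ does not depend on $t$.

By (\ref{vec}) the sequences $\Psi_k^\pm(t)$ define vectors $\Psi^\pm(t)$ in $\cH_\infty$. We use the forms $X=\cF(\xi)$, $B(g)$ and $W(g)\cF(\xi)W(g)^*$, whose bounds are uniform in $k$. Since $3/10<1/3$ the high energy tails are uniformly small, and
\be
\phi_X(t)\equiv\lim_k\phi_X^k(t)=\lan\Psi^+(t),X\Psi^-(t)\ran
\ee
On the right $X$ is the corresponding form of the free field in lemma \ref{free}.

For $Y=\cF(\xi)$ we write $Y_j=\cF((i\pa_0)^j\xi)$, so that $Y_{j+1}=[H,Y_j]$. We also write $Y^g=W(g)YW(g)^*$.

\begin{lem}\label{ode}
Let $Y$ be localized in an open cube $D\subset Q$, and let $g$ be real. Suppose that $\im G=0$ and $\curl(G(t)-g)=0$ in $D$, for all $t$ in an interval $I$ not containing zero. Then on $I$
\be\label{chain}
\frac{d}{dt}\,\phi^k_{Y_j^g}(t)=\phi^k_{Y_{j+1}^g}(t)
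\ee
\end{lem}

\pr Suppose first that $G$ is real. On a subinterval $(t_1,t_2)$ where $G=g_1$ is constant, we have $Y_j^g=Y_j^{g_1}$ by corollary \ref{wcomm}. By (\ref{twist}) the function has the form $\lan\Phi,e^{-(t_2-t)H}Y_je^{-(t-t_1)H}\Phi'\ran$, and (\ref{chain}) is clear. The function is continuous at the jumps of $G$, so (\ref{chain}) holds on $I$.

In general replace $G$ by $\re G+w\im G$. The integrated form of (\ref{chain}) is an identity between entire functions of $w$. It holds for real $w$, and hence for $w=i$.

\begin{lem}\label{calculus}
Let $u_0,u_1,\dots$ be locally Lipschitz functions on $(0,b)$ with $|u_j(t)|\leq C_jt^{-r}$ and $|u_j'-u_{j+1}|\leq C_j$. Then each $u_j$ is Lipschitz on $(0,b)$, with a constant depending only on $r$, $b$ and the $C_i$.
\end{lem}

\pr We may assume that $r$ is not an integer. Integrating from $b/2$ replaces $r$ by $\max(r-1,0)$ for every $j$. After finitely many steps all the $u_j$, and so all the $u_j'$, are bounded.

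\bigskip

Whenever lemma \ref{calculus} applies with uniform constants, pointwise convergence on $(0,b)$ implies convergence of the boundary values at zero.

Take $G'=0$. For $Y$ localized in $Q$, lemmas \ref{ode} and \ref{calculus} with $g=0$ show that $\phi_Y$ is smooth up to $t=0$ from each side, with $\phi_Y'=\phi_{[H,Y]}$. By part 2 of lemma \ref{free} this applies to the fields at time zero. For $v\in C_c^\infty(Q,\bbR^3)$ we define the jump of the electric field by
\be
J(v)=\phi_{E(v)}(0+)-\phi_{E(v)}(0-)\hs(G'=0)
\ee
This is a limit of distributions and hence a distribution on $Q$. Let $\phi_0$ be the value of $\phi_1$ at $G'=0$. By (\ref{nonzero}) we have $|\phi_0|\geq\frac12$.

\subsubsection{the jump away from the ray}

\begin{lem}\label{jump}
If $v\in C_c^\infty(Q-\cR)$ then $J(v)=-e_\infty^2\,\phi_0\int v\cdot\bh$.
\end{lem}

\pr By a partition of unity we may assume that $v$ is supported in a small open cube $D$. We can arrange that the closure of $D$ lies in $Q$ and in a half-space $\Pi$ whose closure does not meet $\cR$. Since $\dv\bh=0$ near $D$, there is a real $g_D\in C_c^\infty(Q-\{0\})$ with $\curl g_D=\bh$ in $D$. For $0<\tau<\frac12$ we take
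\be
G'=g_D1_{(0,\tau)}
\ee
This removes the dressing from $D$ at time zero and restores it at time $\tau$. Let $Y=\cF(\xi)$ be localized in $D$.

\medskip\noindent(1.) We claim that for each $k$
\be\label{nojump}
\phi^k_{Y^{g_D}}(0+)=\phi_Y^k(0-)
\ee
Here $k$ is fixed, and constants may depend on it. Let $g$ be the field given by part 2 of lemma \ref{local} for the half-space $\Pi$, in the present units. Then $\curl(g-g_D)=0$ in $D$, so $Y^g=Y^{g_D}$. For small $\eta$ let $G^\eta$ be equal to $G$ for $|t|>\eta$, equal to $g$ on $(0,\eta)$, and zero on $(-\eta,0)$.

Consider the insertions with the source $G^\eta$. By (\ref{redress}) there are vectors $\Phi,\Phi'$ such that
\be
\begin{split}
\phi^k_{Y^g}(t)&=\lan\Phi,e^{-(\eta-t)H}\,Ye^{-tH}M'\,e^{-\eta H}\Phi'\ran\hs0<t<\eta\\
\phi^k_{Y}(t)&=\lan\Phi,e^{-\eta H}\,M'e^{tH}Y\,e^{-(\eta+t)H}\Phi'\ran\hs-\eta<t<0
\end{split}
\ee
Since $M'$ commutes with $Y$, the limits at $t=0$ agree. So (\ref{nojump}) holds for $G^\eta$.

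The sources $G^\eta$ vanish in a fixed neighborhood of the two fermions, and $\|G^\eta-G\|_*\to0$ as $\eta\to0$. By lemmas \ref{slab} and \ref{smooth} the insertions converge for $t\neq0$, and they are bounded by a negative power of $|t|$ uniformly in $\eta$. Lemma \ref{ode} applies on $(0,\tau)$ with $g_D$, and on $(-\frac12,0)$ with zero. By lemma \ref{calculus} the boundary values converge, and (\ref{nojump}) follows.

\medskip\noindent(2.) Next let $k\to\infty$ at fixed $\tau$. By (\ref{vec}) and lemmas \ref{ode} and \ref{calculus}, the functions $\phi^k_{Y_j^{g_D}}$ on $(0,\tau]$ are Lipschitz uniformly in $k$. So are the $\phi_{Y_j}^k$ on $[\tau,\frac12)$ and on $(-\frac12,0)$. Hence (\ref{nojump}) and the integrated equations (\ref{chain}) hold in the limit.

In the limit $Y_j^{g_D}=Y_j+c_j$ by lemma \ref{free}, where $c_j=i[B(g_D),Y_j]$ is a number. Therefore $\phi_{Y_j}$ is continuous at $t=\tau$, and
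\be\label{limitchain}
\phi_{Y_j}'=\phi_{Y_{j+1}}+c_{j+1}\phi_1\,1_{(0,\tau)}\hs\phi_Y(0+)-\phi_Y(0-)=-c_0\,\phi_1
\ee

\medskip\noindent(3.) Finally let $\tau\to0$. Then $\|G'\|_*\to0$. So $\phi_1\to\phi_0$, and for $t\neq0$ the insertions converge to those with $G'=0$. By (\ref{vec}) and (\ref{limitchain}), lemma \ref{calculus} applies on $(0,\frac12)$ and on $(-\frac12,0)$ with constants independent of $\tau$. So for $G'=0$ the jump of $\phi_Y$ is $-c_0\phi_0$.

Take $Y=E(v)$. By (\ref{maxwell}) we have $c_0=e_\infty^2\int v\cdot\bh$. This completes the proof.

\subsubsection{the ray}

The ray cannot be separated from the two fermions by a plane, so lemma \ref{local} says nothing there. We use a regularity estimate instead.

\begin{lem}\label{H1}
For $v=\curl g$ with $g$ supported in a fixed compact subset of $Q-\{0\}$,
\be
|J(v)|\leq C\|v\|_{H^1}
\ee
\end{lem}

\pr We estimate $\phi_{E(v)}(0+)$; the other side is the same. All supports below lie in a slightly larger compact subset of $Q-\{0\}$.

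By (\ref{Nbound}) the analytic function $G'\mapsto\phi_1^k$ is bounded on $\|G'\|_*\leq1$, uniformly in $k$. So its derivative at zero in the direction $G'$ is at most $C\|G'\|_*$.

Let $G'=g1_{(s,t)}$ with $g$ real and $0<s<t<\frac12$. For real $w$ we have $T_{s,t}(G_k+wG')=W(wg)T_{s,t}(G_k)W(wg)^*$. Hence the derivative is $i(\phi^k_{B(g)}(t)-\phi^k_{B(g)}(s))$. The differentiation is justified by lemma \ref{smooth}, which puts all the vectors in the form domain of $B(g)$. By (\ref{maxwell}) the limit as $k\to\infty$ is $-\int_s^t\phi_{E(\curl g)}(u)du$. By linearity
\be\label{dual}
\B|\int_0^{1/2}\phi_{E(\curl G'(t))}(t)\,dt\B|\leq C\|G'\|_*
\ee
for all real step functions supported in compact subintervals of $(0,\frac12)$. Here the insertions are those with no perturbation. Since they are bounded up to $t=0$, the estimate extends to finite sums of terms $\chi(t)g$ with $\chi$ continuous.

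Let $\chi_1$ be smooth on $[0,\infty)$ and supported in $[0,1)$, with $\chi_1(0)=0$ and $\chi_1'(0)=1$. For $\ep\leq\frac14$ put $\chi(t)=\ep\chi_1(t/\ep)$. By (\ref{maxwell}) we have $\phi_{E(v)}''=-\phi_{E(\De v)}$. Integrating by parts,
\be
\phi_{E(v)}(0+)=-\int_0^\infty\B(\chi''(t)\phi_{E(v)}(t)+\chi(t)\phi_{E(\De v)}(t)\B)dt
\ee
So (\ref{dual}) with $G'=\chi''g+\chi\De g$ gives
\be\label{eps}
|\phi_{E(v)}(0+)|\leq C\ep^{1/8}\B(\ep^{-1}\|v\|_2+\ep\|\De v\|_2\B)
\ee

Let $\beta_\ep$ be a mollifier on $\bbR^3$ supported in a ball of radius $\ep$. Let $\ep_i=2^{-i}\ep_0$ with $\ep_0$ small and fixed. Write
\be
v=v*\beta_{\ep_0}+\sum_{i\geq0}v_i\hs v_i=v*(\beta_{\ep_{i+1}}-\beta_{\ep_i})
\ee
Each term is a curl, and the series converges in $C_c^\infty$. We have $\|v_i\|_2\leq C\ep_i\|\nabla v\|_2$ and $\|\De v_i\|_2\leq C\ep_i^{-1}\|\nabla v\|_2$. Apply (\ref{eps}) to $v_i$ with $\ep=\ep_i$, and to the first term with $\ep=\ep_0$. Since $\sum_i\ep_i^{1/8}$ converges, the lemma follows.

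\subsubsection{Gauss's law}

On $Q-\{0\}$ consider the distribution
\be
J'=J+e_\infty^2\,\phi_0\,\bh
\ee
By lemma \ref{jump} it is supported on the ray $\cR$. By (\ref{maxwell}) we have $J(\nabla\la)=0$ for all $\la\in C_c^\infty(Q)$, and $\dv\bh=0$ away from the origin. So $\dv J'=0$. By lemma \ref{H1} we have $\curl J'\in H^{-2}_{\rm loc}$. Hence $\De J'=-\curl\curl J'$ is in $H^{-3}_{\rm loc}$, and by elliptic regularity $J'\in H^{-1}_{\rm loc}$.

A line in $\bbR^3$ has zero capacity: using a logarithmic cutoff, any test function is an $H^1$ limit of test functions which vanish near the line. Therefore $J'=0$ on $Q-\{0\}$.

Now take $\la\in C_c^\infty(Q)$ equal to $1$ near the origin. Then $\nabla\la$ is supported in $Q-\{0\}$, and
\be
0=J(\nabla\la)=-e_\infty^2\,\phi_0\int\nabla\la\cdot\bh=e_\infty^2\,\phi_0
\ee
This is impossible since $e_\infty>0$ and $|\phi_0|\geq\frac12$. Hence $e_\infty=0$, and by (\ref{KL}) the field $F$ vanishes. This completes the proof of theorem \ref{main}.

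\end{document}
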